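\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Implosion for chemotaxis models]{Implosion for the chemotaxis-fluid model with signal consumption and for the chemorepulsion model: Finite-time blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that neither consumption of an attractant nor production of a repellent rules out chemotactic blow-up in fully parabolic systems with linear diffusion. First, the three-dimensional chemotaxis-Navier-Stokes system with oxygen consumption and flux $n^m\nabla c$, $2<m<6$, has smooth solutions whose density blows up in finite time while the velocity stays bounded. No quadratic logistic source prevents this. Second, without fluid and in dimension six, blow-up occurs for every $m\in(1,2)$, so the exponent $m=1$ in the recent global regularity theorem of Shi, Wang and Yang is sharp. Third, the classical chemorepulsion system has solutions that blow up in every dimension $d\geq7$, which answers the question of its global solvability negatively in these dimensions. All results hold in arbitrary smooth bounded domains. The singularities are self-similar implosions of a hyperbolic system, and their profiles are constructed without computer assistance.
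\end{abstract}

\maketitle

\section{Introduction}

Aerobic bacteria swim up the gradient of the oxygen that they consume. Keller and Segel \cite{KS} modelled this by a cross-diffusion system, and Tuval et al.\ \cite{Tuval} coupled it to the motion of the surrounding liquid. The prototype of their model reads
\begin{equation}\label{CNS}
\left\{
\begin{aligned}
&\partial_tn+u\cdot\nabla n=\Delta n-\dv(n\nabla c),\\
&\partial_tc+u\cdot\nabla c=\Delta c-nc,\\
&\partial_tu+(u\cdot\nabla)u+\nabla\mathsf p=\Delta u+n\nabla\phi,\qquad \dv u=0.
\end{aligned}
\right.
\end{equation}
Here $n$ is the cell density, $c$ the oxygen concentration, $u$ the velocity, $\mathsf p$ the pressure and $\phi$ a given potential. The basic question about \eqref{CNS} and its variants is whether the cells can form a singularity. They deplete the signal wherever they gather, so the feedback works against aggregation, and most of the theory consists of global existence theorems (see the survey \cite{LW}).

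In the plane, global solutions were obtained by Duan, Lorz and Markowich \cite{DLM} and by Winkler \cite{W12}. Zhai and Zhang \cite{ZZ} added a random force. Zhang and Liu \cite{ZL}, whose paper is our starting point, treated random forcing together with fractional dissipation, and used a quadratic logistic source to close their estimates.

In higher dimensions, classical solutions were long known only for small signals \cite{Tao11}, and weak solutions otherwise \cite{TW,W16}. Recently Shi, Wang and Yang proved large-data global regularity for the Stokes version of \eqref{CNS} in $\R^3$ \cite{SWY1}, and for the fluid-free system in bounded domains of every dimension \cite{SWY2}. The singular solutions of consumption models that we know from the literature rely on missing or degenerating diffusion. Diffusion terms are dropped in \cite{RZ,JK}. In \cite{WW}, and in the result recalled in \cite{W26}, the cell diffusivity decays at high density and the signal solves an elliptic Dirichlet problem.

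The same negative feedback appears in its simplest form in the chemorepulsion system
\begin{equation}\label{CR}
\left\{
\begin{aligned}
&\partial_tn=\Delta n+\dv(n\nabla w),&&\text{in }(0,T)\times\Omega,\\
&\partial_tw=\Delta w-w+n,&&\text{in }(0,T)\times\Omega,
\end{aligned}
\right.
\end{equation}
which has the coercive Lyapunov functional $\int(n\ln n+\frac12|\nabla w|^2)$. Cie\'slak, Lauren\c{c}ot and Morales-Rodrigo \cite{CLM} constructed global classical solutions for $d=2$ and global weak solutions for $d=3,4$. Global classical solvability for $d\geq3$ has remained open. We refer to \cite{CFHS} for the status of the problem, and to \cite{Tao13} for a positive result with a weakened flux.

The purpose of this paper is to show that this feedback can itself create a singularity. Besides \eqref{CR}, we consider
\begin{equation}\label{KSNS}
\left\{
\begin{aligned}
&\partial_tn+u\cdot\nabla n=\Delta n-\dv(n^m\nabla c)+\kappa n-\mu n^2,&&\text{in }(0,T)\times\Omega,\\
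&\partial_tc+u\cdot\nabla c=\Delta c-nc,&&\text{in }(0,T)\times\Omega,\\
&\partial_tu+(u\cdot\nabla)u+\nabla\mathsf p=\Delta u+n\nabla\phi,\quad\dv u=0,&&\text{in }(0,T)\times\Omega.
\end{aligned}
\right.
\end{equation}
Throughout, $\Omega\subset\R^d$ is a smooth bounded domain, the functions $n,c,w$ satisfy homogeneous Neumann conditions, and $u=0$ on $\partial\Omega$. The \emph{fluid-free system} consists of the first two equations of \eqref{KSNS} with $u\equiv0$.

Three features of \eqref{KSNS} deserve mention.
\begin{enumerate}[1.]
\item Every equation keeps its full linear diffusion, the taxis is attractive, and the sensitivity has no singularity in $c$.
\item The logistic source of \cite{ZL} is allowed with arbitrary coefficients $\kappa\in\R$ and $\mu\geq0$. In particular it may be absent, or as strong as we like.
\item The only other change from \eqref{CNS} is the exponent $m$, which measures how the chemotactic response grows with the density.
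\end{enumerate}

We work under one of the following assumptions.
\begin{itemize}[leftmargin=1.3cm]
\item[\textbf{(H1)}] $d=3$ and $2<m<6$.
\item[\textbf{(H2)}] $d\in\{4,6\}$ and $6/d<m<2$.
\item[\textbf{(H3)}] $d\geq7$ and $m=1$.
\end{itemize}
Write $\jy=(1+|y|^2)^{1/2}$. Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega\subset\R^d$ be any smooth bounded domain, and let $x_0\in\Omega$, $\kappa\in\R$, $\mu\geq0$.
\begin{itemize}[leftmargin=0.8cm]
\item[(1)] Assume (H1). Let $\phi\in C^\infty(\overline\Omega)$, and let $u_0\in C_0^\infty(\Omega;\R^3)$ be divergence free. There are positive $n_0,c_0\in C^\infty(\overline\Omega)$ such that the classical solution of \eqref{KSNS} with data $(n_0,c_0,u_0)$ blows up at a finite time $T$. The functions $u$, $c$ and $1/c$ stay bounded.
\item[(2)] Assume (H2). Then the same conclusion holds for the fluid-free system.
\item[(3)] Assume (H3). There are $n_0>0$ and $w_0\geq0$ in $C^\infty(\overline\Omega)$ such that the classical solution of \eqref{CR} blows up at a finite time $T$.
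\end{itemize}
In each case the data are constant near $\partial\Omega$, and $n$ stays bounded away from the point $x_0$. Moreover, there are $a\in(0,\frac12)$, $\theta>0$ and a smooth radial function $N\asymp\jy^{-b/a}$, where $b=2(1-a)/m$, such that near $x_0$
\begin{equation}\label{asym}
n(t,x)=\frac1{(T-t)^{b}}\,N\Big(\frac{x-x_0}{(T-t)^a}\Big)\Big[1+O\Big(\big(|x-x_0|+(T-t)^a\big)^\theta\Big)\Big].
\end{equation}
\end{theorem}

Some remarks on Theorem \ref{main} are in order.

\begin{itemize}[leftmargin=0.8cm]
\item[\textbf{(a)}] What is new:
\begin{itemize}[leftmargin=0.45cm]
\item[$\bullet$] Part (1) gives a singularity for a uniformly parabolic chemotaxis-consumption-fluid system in the physical dimension. It is caused by the cells and not by the Navier-Stokes equations.
\item[$\bullet$] For $m=1$ and $\kappa=\mu=0$, every smooth solution of the fluid-free system is global \cite{SWY2}. By part (2), this fails in dimension six for every $m\in(1,2)$. Adding dummy variables gives the same conclusion on $\Omega\times\mathbb T^{d-6}$ for all $d>6$.
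\item[$\bullet$] Part (3) concerns \eqref{CR} with no modification. It shows that the question left open in \cite{CLM,CFHS} has a negative answer for all $d\geq7$.
\end{itemize}

\item[\textbf{(b)}] Strategy of the proof and its sources:
\begin{itemize}[leftmargin=0.45cm]
\item[$\bullet$] (\textbf{Mechanism}) Without diffusion, negative feedback makes the system hyperbolic, and converging waves can focus. If they do so at the length scale $(T-t)^a$ with $a<\frac12$, diffusion is a lower-order effect. We take this idea from the work of Merle, Rapha\"el, Rodnianski and Szeftel on compressible fluids and the defocusing Schr\"odinger equation \cite{MRRS,MRRSnls}.
\item[$\bullet$] (\textbf{Profiles}) The profile must cross a sonic point smoothly. As in \cite{MRRS,BCG}, we use the oscillation of an analytic invariant curve between consecutive resonances. Kristiansen and Szmolyan \cite{KrSz} studied this oscillation for general saddle-nodes. In \cite{MRRS} it is derived from the non-vanishing of a constant that is checked numerically. We prove instead that if the oscillation fails near the saddle-node, then a certain separatrix is analytic for all $a$ up to $a=1$. There the equation is simple enough to give a contradiction.
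\item[$\bullet$] (\textbf{Perturbation}) We prove that the linearized flow has only finitely many growing or slowly decaying modes, and remove them by Brouwer's theorem. This scheme comes from \cite{MRRS,BCG}. For non-radial perturbations see \cite{CGSS}, and for adapted weights see \cite{CCSV}. Our energy contains a cross term, which reduces the required repulsivity of the profile to the monotonicity of one scalar function.
\end{itemize}

\item[\textbf{(c)}] Problems left open:
\begin{itemize}[leftmargin=0.45cm]
\item[$\bullet$] Our profiles require $md>6$. We do not treat \eqref{CR} for $3\leq d\leq6$, nor \eqref{KSNS} for $d=3$ with $1<m\leq2$ or $m\geq6$.
\item[$\bullet$] We do not claim that the blow-up is stable. With a random force as in \cite{ZL}, our choice of data would depend on the future of the noise. It would be interesting to know whether blow-up can then have positive probability.
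\end{itemize}
\end{itemize}

Section 2 contains three lemmas on planar vector fields. Section 3 constructs the self-similar approximate solutions. Section 4 corrects them to exact solutions and proves Theorem \ref{main}. A computation needed in odd dimensions $d\geq7$ is given in Section 5.

\section{The analytic theory of planar nodes}

Let $V_a$ be a real analytic planar vector field that depends analytically on a real parameter $a$. Let $O_0=O_0(a)$ be an equilibrium with eigenvalues $0<\lambda_-\leq\lambda_+$, and put $\nu=\lambda_+/\lambda_-$. We use the Poincar\'e-Dulac theorem with parameters \cite[\S\S24, 36]{Arnold}. It provides, near any $a_1$, local coordinates $(X,Y)$ centred at $O_0$ and jointly analytic in the point and in $a$, with the following property. If $\nu(a_1)\notin\{2,3,\dots\}$, then $V_a$ is linear. If $\nu(a_1)=j\in\{2,3,\dots\}$, then $V_a$ takes the form
\begin{equation}\label{PD}
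\dot X=\lambda_-X,\qquad\dot Y=\lambda_+Y+\lambda_-R(a)X^j.
\end{equation}
In this section $\nu>1$, and we write the linear case as \eqref{PD} with $j=1$ and $R\equiv0$.

\begin{definition}
An orbit leaving $O_0$ is \emph{slow} if it is tangent to the eigenvector of $\lambda_-$, that is, if it is not contained in $\{X=0\}$. It is \emph{analytic} if, near $O_0$, it lies on a nonsingular analytic curve through $O_0$.
\end{definition}

The slow orbits are given by
\begin{equation}\label{orbits}
Y=\frac{RX^j}{j-\nu}+C|X|^\nu\quad(\nu\neq j),\qquad Y=RX^j\ln|X|+CX^j\quad(\nu=j).
\end{equation}
If $\nu\notin\mathbb N$, exactly those with $C=0$ are analytic. Together with $O_0$ they form an analytic curve $\mathcal W_a$. If $\nu=j$, a slow orbit is analytic if and only if $R=0$.

\begin{lemma}\label{ident}
Let $\Gamma_a$ be slow orbits that depend analytically on $a$ in an open interval $I$. If $\Gamma_a$ is analytic for all $a$ in a subinterval, then it is analytic for all $a\in I$.
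\end{lemma}

\begin{proof}
Locally in $a$, choose a point $(X_0,Y(a))\in\Gamma_a$ with $X_0\neq0$ fixed. By \eqref{orbits}, $\Gamma_a$ is analytic if and only if the analytic function $(j-\nu(a))Y(a)-R(a)X_0^j$ vanishes. The identity theorem gives the claim.
\end{proof}

\begin{lemma}\label{match}
Let $\Gamma_a^\pm$ be slow orbits that leave $O_0$ in opposite directions and depend continuously on $a$. Suppose that $\nu$ maps a compact interval $I$ bijectively onto $[l,l+2]$ for an integer $l\geq2$, and that $\Gamma_a^+$ is analytic for no $a\in I$. Then there is $a\in I$ with $\nu(a)\notin\mathbb N$ such that, near $O_0$, $\Gamma_a^-$ lies on $\mathcal W_a$ and $\Gamma_a^+$ lies on a prescribed side of $\mathcal W_a$.
\end{lemma}

\begin{proof}
Take positively oriented coordinates with $\pm X>0$ on $\Gamma^\pm_a$. For $\nu\notin\mathbb N$, let $C_\pm$ be the constants of $\Gamma_a^\pm$ in \eqref{orbits}. They are locally continuous in $a$. Their signs tell on which side of $\mathcal W_a$ the orbits lie, so these signs do not depend on the coordinates.

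By assumption $C_+\neq0$, and $R\neq0$ when $\nu=j\in\{l,l+1,l+2\}$. Evaluating \eqref{orbits} at $X=\pm X_0$ gives
\[
C_\pm X_0^\nu=\frac{R\,(\pm X_0)^j}{\nu-j}+O(1)\qquad\text{as }\nu\to j.
\]
Hence $C_+$ has opposite signs for $\nu\in(l,l+1)$ and $\nu\in(l+1,l+2)$. Choose the interval on which it has the prescribed sign. Near an endpoint $j$ of this interval, $\operatorname{sgn}C_-=(-1)^j\operatorname{sgn}C_+$. Thus $C_-$ has opposite signs near the two endpoints, and it vanishes in between.
\end{proof}

The next lemma will be used to verify the hypothesis on $\Gamma_a^+$. Continuation along lines in complex time, as in its proof, is a standard device for unfoldings of saddle-nodes (cf.\ \cite{Glu}).

\begin{lemma}\label{dich}
Let $V_\epsilon$ have equilibria $O_0(\epsilon)$ and $O_1(\epsilon)$, all depending analytically on $\epsilon$ near $0$. Assume that $O_0-O_1$ has a simple zero at $\epsilon=0$, and that
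\[
\operatorname{tr}DV_0(O_0)>0,\qquad\det DV_\epsilon(O_0)=c_1\epsilon+O(\epsilon^2),\quad c_1>0.
\]
Then for small $\epsilon>0$ there is an orbit $\Gamma_\epsilon$ from $O_0$ to $O_1$, whose direction of arrival makes an angle $O(\epsilon)$ with $O_1-O_0$. If $\Gamma_{\epsilon_i}$ is analytic for a sequence $\epsilon_i\downarrow0$, then $\Gamma_\epsilon$ is analytic for all small $\epsilon>0$.
\end{lemma}

\begin{proof}
\emph{Step 1 (Reduction).} Choose affine coordinates $(x,z)$, analytic in $\epsilon$, such that $O_1=(0,0)$, $O_0=(\epsilon,0)$, and the $z$-axis is the eigenline of the eigenvalue $\lambda_+>0$ when $\epsilon=0$. Then
\[
V_\epsilon=x(x-\epsilon)(f_1,f_2)+z(g_1,g_2)
\]
with analytic $f_i,g_i$. At $x=z=\epsilon=0$ we have $g_1=0$, $g_2=\lambda_+$ and $f_1=c_1/\lambda_+>0$. A curve $z=x(x-\epsilon)Y(x)$ is invariant if
\begin{equation}\label{BB}
x(x-\epsilon)\frac{\mathrm dY}{\mathrm dx}=H(x,Y,\epsilon):=\frac{f_2+Yg_2}{f_1+Yg_1}-(2x-\epsilon)Y.
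\end{equation}
Here $H(0,Y,0)=\alpha(Y-Y_*)$ with $\alpha>0$ and $Y_*\in\R$. Fix $r>0$ such that $H$ is holomorphic and
\begin{equation}\label{Hclose}
|H-\alpha(Y-Y_*)|\leq\alpha/2\qquad\text{for complex }|x|,|\epsilon|\leq r,\quad|Y-Y_*|\leq2.
\end{equation}
For small $\epsilon>0$, the function $H(0,\cdot,\epsilon)$ has a unique zero near $Y_*$. It determines an eigendirection of the saddle $O_1$. The corresponding separatrix gives the unique solution $Y_\epsilon$ of \eqref{BB} that is holomorphic at $x=0$ and has $Y_\epsilon(0)$ near $Y_*$. This solution is real for real $x$.

\emph{Step 2 (Continuation to a fixed disc).} Put $x=\epsilon/(1-e^{\epsilon t})$, with $t\in\mathbb C$ taken modulo $2\pi i/\epsilon$. Then \eqref{BB} becomes $\mathrm dY/\mathrm dt=H$. The ends $\operatorname{Re}t=+\infty$ and $\operatorname{Re}t=-\infty$ correspond to $x=0$ and $x=\epsilon$. Let $L=2/r$. For small $\epsilon$, we have $|x|\leq r$ outside the disc $|t|<L$, and $|x|\geq1/(6L)$ in the disc $|t|\leq5L$.

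Consider a segment of direction $-1$ or $-1-i$ that avoids $|t|<L$. By \eqref{Hclose}, $|Y-Y_*|$ strictly decreases along it whenever $|Y-Y_*|=1$. So the bound $|Y-Y_*|\leq1$ propagates along such segments. Using horizontal lines, we continue $Y_\epsilon$, with this bound, to the complement of the half-strip $\{\operatorname{Re}t\leq L,\ |\operatorname{Im}t|<L\}$. The line $\operatorname{Im}t=\pi/\epsilon$ corresponds to $0<x<\epsilon$, where $\dot x<0$, and it gives the orbit $\Gamma_\epsilon$.

Next we start from $\{\operatorname{Im}t=L,\ \operatorname{Re}t<-L\}$ and continue in the direction $-1-i$. This covers $\{\operatorname{Re}t<-4L,\ -2L<\operatorname{Im}t\leq L\}$. If $\Gamma_\epsilon$ is analytic, then $Y_\epsilon$ is holomorphic and single valued near $x=\epsilon$. The two continuations then agree in $-2L<\operatorname{Im}t<-L$ for very negative $\operatorname{Re}t$, and hence for $\operatorname{Re}t<-4L$. Therefore $Y_\epsilon$ is holomorphic in $|x|<1/(6L)$ and satisfies $|Y_\epsilon-Y_*|\leq1$ there.

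\emph{Step 3 (Dependence on $\epsilon$).} Let $\mathcal A^0$ be the Banach space of functions that are holomorphic in $|x|<1/(7L)$ and continuous on the closure, and let $\mathcal A^1=\{Y:Y_x\in\mathcal A^0\}$. By Montel's theorem, a subsequence of $Y_{\epsilon_i}$ converges in $\mathcal A^1$ to some $Y_0$, and $Y_0(0)=Y_*$. The map
\[
\Psi(Y,\epsilon)=x(x-\epsilon)Y_x-H(x,Y,\epsilon)\in\mathcal A^0
\]
is holomorphic near $(Y_0,0)$ and vanishes at this point. Its derivative in $Y$ is $y\mapsto x^2y_x-H_Y(x,Y_0,0)y$. This is a compact perturbation of the Fredholm operator $y\mapsto x^2y_x$. It is injective, as one sees from the lowest Taylor coefficient of $y$ and $\alpha\neq0$.

Let $\mathbf Q$ be a bounded projection onto its range. By the implicit function theorem, the solutions of $\mathbf Q\Psi=0$ near $(Y_0,0)$ form a holomorphic curve $\widetilde Y(\epsilon)$. The holomorphic function $\Psi(\widetilde Y(\epsilon),\epsilon)$ vanishes along the subsequence, and so it vanishes identically. By the uniqueness in Step 1, $Y_\epsilon=\widetilde Y(\epsilon)$ for small $\epsilon>0$. In particular $Y_\epsilon$ is holomorphic at $x=\epsilon$.
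\end{proof}

\section{Construction of approximate solutions}

\subsection{The self-similar system}

The leading part of both \eqref{CR} and \eqref{KSNS} will be
\begin{equation}\label{hyp}
\partial_tn=\dv(n^mq),\qquad\partial_tq=\nabla n,\qquad q=\nabla w.
\end{equation}
For $0<a\leq1$ we set
\[
k=\frac2m,\quad\beta=2(1-a),\quad b=\frac\beta m,\quad\gamma=1-2a,\quad\vartheta=a+b-1,\quad E=ad+\gamma-b.
\]
With $\tau=T-t$, $y=x/\tau^a$ and $r=|y|$, we seek solutions of \eqref{hyp} of the form
\begin{equation}\label{ansatz}
n=\tau^{-b}N(y),\quad q=\tau^{-\vartheta}\bar q(y),\qquad N^m=r^2P(r),\quad mN^{m-1}\bar q=Q(r)\,y.
\end{equation}
A prime on a radial function denotes $r\,\mathrm d/\mathrm dr$. Put
\[
\rho=2+\frac{P'}P,\quad p=a-\frac Qm,\quad\Lambda=a(a-Q)-P,\quad\Pi=EQ-a\beta,\quad J=(d+k)Q-2.
\]
The two equations in \eqref{hyp} become
\[
\beta+a\rho=dQ+Q'+\frac{Q\rho}m,\qquad\vartheta Q+a\Big[Q'+Q+\Big(\frac1m-1\Big)Q\rho\Big]=P\rho.
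\]
Equivalently,
\begin{equation}\label{ODE}
Q'=p\rho-(dQ-\beta),\qquad P'=(\rho-2)P,\qquad\Lambda\rho=\Pi.
\end{equation}
Hence $\Lambda\,(Q',P')=(F,G)=:V_a(Q,P)$, where
\begin{equation}\label{FG}
\begin{split}
F&=p\Pi-(dQ-\beta)\Lambda=p(\Pi-2\Lambda)-J\Lambda=Q\big[(ad-E/m)Q-a\big]+(dQ-\beta)P,\\
G&=P(\Pi-2\Lambda)=P\big[aJ+2P-(k-1)Q\big].
\end{split}
\end{equation}
We call $\{\Lambda=0\}$ the sonic line. A dot denotes the derivative along $V_a$. Note that
\begin{equation}\label{coop}
F_P=dQ-\beta,\qquad G_Q=(E+2a)P.
\end{equation}

Under (H1) we have $\frac13<k<1$, and we put $a_*=\frac{1+k}{d+k}$. Under (H2) or (H3) we have $1<k\leq2$, and we let $a_*$ be the positive root of $\Theta(a)=(d+k)a^2-2a-(k-1)$.

\begin{lemma}\label{param}
We have $a_*<\frac12$. For $a\in[a_*,1]$ the following hold.
\begin{enumerate}[(i)]
\item $E\geq\beta$, with equality only if $k<1$ and $a=a_*$. Also $ad-E=b-\gamma>0$.
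\item $b<a$ under (H1), and $b<1$ under (H2).
\end{enumerate}
\end{lemma}

\begin{proof}
We have $E-\beta=a(d+k)-(1+k)$ and $b-\gamma=k-1+(2-k)a$. Under (H1), $a_*<\frac12$ because $k<1$. Moreover $b-\gamma\geq\frac{3k-1}{3+k}>0$ and $\frac ba\leq\frac{2k}{1+k}<1$.

For $k>1$, clearly $b>\gamma$. The other claims follow from
\[
\Theta\Big(\frac12\Big)=\frac{d-3k}4>0,\qquad\Theta\Big(\frac{1+k}{d+k}\Big)=-\frac{(k-1)(d-1)}{d+k}<0,
\]
and from $\Theta(1-\frac1k)=\frac{k-1}{k^2}[(d-3)k-d]$, which is negative under (H2).
\end{proof}

\subsection{The phase portrait}

The field $V_a$ vanishes at the sonic point
\[
O_0=(Q_0,P_0)=\Big(\frac{a\beta}E,\ \frac{a^2(E-\beta)}E\Big),
\]
where $\Lambda=\Pi=0$. It also vanishes at
\[
O_1=(Q_1,P_1)=\Big(\frac2{d+k},\frac{k-1}{d+k}\Big)\ \text{ if }k>1,\qquad O_1=\Big(\frac a{ad-E/m},0\Big)\ \text{ if }k<1.
\]
By \eqref{FG}, there is no other equilibrium with $P>0$. By Lemma \ref{param}, $Q_0>\beta/d$ when $a_*\leq a<1$.

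\begin{lemma}\label{equil}
For $a\in(a_*,1]$ we have $Q_0<Q_1<a$, and $J<0$ for $Q<Q_1$. The point $O_1$ is a saddle whose stable direction has negative slope. The point $O_0$ is an unstable node. If $a<1$, then $\nu>1$, the slow direction at $O_0$ has negative slope, and the other eigendirection has positive slope. Finally, the hypotheses of Lemma \ref{dich} hold with $\epsilon=a-a_*$.
\end{lemma}

\begin{proof}
Let $k>1$. At $O_1$ we have $\Lambda=\Theta(a)/(d+k)>0$, so $Q_1<a$. Also $E(Q_1-Q_0)=\Pi=2\Lambda$ and $\det DV_a=-2(d+k)P\Lambda<0$ there. In particular $O_0=O_1$ at $a=a_*$, where $Q_1-Q_0$ and $J(Q_0)$ have simple zeros.

Let $k<1$. The number $ad-E/m$ increases with $a$ and equals $1$ at $a_*$. Hence $Q_1<a$ for $a>a_*$. Also $O_0=O_1=(a_*,0)$ at $a=a_*$, where $P_0$ has a simple zero. For $a_*<a<1$ we have $F(Q_0,0)=-(dQ_0-\beta)P_0<0$, which gives $Q_0<Q_1$. For $a=1$ this inequality is trivial. The identity
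\[
2(ad-E/m)-a(d+k)=(1-k)\big(a(d+k)-k\big)
\]
shows that $J(Q_1)<0$ for $a\geq a_*$. The eigenvalues at $O_1$ are $a$ and $\Pi-2\Lambda=J\Lambda/p<0$.

In both cases $F_P>0$ and $G_Q\geq0$ at $O_1$, and the stable direction has negative slope. At $O_0$ we compute
\begin{equation}\label{trdet}
\operatorname{tr}DV_a=pE+a(dQ_0-\beta)+2P_0>0,\qquad\det DV_a=-EP_0J(Q_0).
\end{equation}
The determinant is positive for $a>a_*$ and has a simple zero at $a_*$. The off-diagonal entries \eqref{coop} are nonnegative at $O_0$, and they are positive for $a_*<a<1$. This gives the remaining claims.
\end{proof}

\begin{lemma}\label{conn}
\begin{enumerate}[(i)]
\item For $a\in(a_*,1]$, the stable separatrix $\Gamma_a^+$ of $O_1$ that arrives from $Q<Q_1$ comes from $O_0$. On it $Q_0<Q<Q_1$, $F>0>G$ and $\Lambda>0$.
\item For $a\in(a_*,1)$, system \eqref{ODE} has a solution for which $Q$ and $r^2P>0$ are analytic functions of $r^2$ near $r=0$. Its orbit $\Gamma_a^-$ runs into $O_0$ as $r$ increases. On it $\beta/d<Q<Q_0$, $F<0<G$ and $\Lambda<0$.
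\end{enumerate}
Both orbits depend analytically on $a$. For $a<1$ they are slow, and they leave $O_0$ in opposite directions.
\end{lemma}

\begin{proof}
Consider the quadrant $Q>\beta/d$, $P>0$. We have $\dot F=F_PG$ where $F=0$, and $\dot G=G_QF$ where $G=0$. By \eqref{coop}, each of the conditions $F>0>G$ and $F<0<G$ is therefore preserved by the backward flow in this quadrant. If $a<1$, neither condition can hold on $Q=Q_0$, where $F$ and $G$ both have the sign of $-\Lambda$. If $a=1$, the line $Q=Q_0=0$ is invariant.

(i) Near $O_1$ we have $F>0>G$ on the separatrix, by Lemma \ref{equil}. So its backward orbit is monotone and stays in $Q_0<Q<Q_1$. There $G<0$ gives $2\Lambda>\Pi>0$. The backward orbit is thus bounded, and it converges to an equilibrium, which must be $O_0$.

(ii) In the variables $(Q,1/P)$ and the time $\ln r$, system \eqref{ODE} is analytic near $(\beta/d,0)$. This point is a saddle with eigenvalues $-d$ and $2$. Its unstable manifold is parametrized analytically by $r^2$, and this gives the solution. Since $\Pi(\beta/d)<0$, both $\rho$ and $Q-\beta/d$ are positive multiples of $r^2$ to leading order. So $Q'>0>P'$ and $\Lambda<0$ for small $r$, that is, $F<0<G$. While $\Lambda<0$, increasing $r$ corresponds to the backward flow of $V_a$. Hence the orbit stays in $\beta/d<Q<Q_0$, where $G>0$ gives $2\Lambda<\Pi<0$ and $P>P_0$. It converges monotonically to $O_0$.

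Invariant manifolds of hyperbolic saddles depend analytically on parameters. Both orbits have negative slope, so they are slow by Lemma \ref{equil}.
\end{proof}

\begin{lemma}\label{nonan}
There is $\epsilon_0>0$ such that $\Gamma_a^+$ is analytic for no $a\in(a_*,a_*+\epsilon_0)$.
\end{lemma}

\begin{proof}
At $a=a_*$ we have $F_Q,F_P>0$ at $O_0$. So the kernel of $DV_{a_*}(O_0)$, which is the limiting direction of $O_1-O_0$, is not vertical. The orbit in Lemma \ref{dich} thus arrives from $Q<Q_1$, and it is $\Gamma_a^+$. Suppose the claim is false. By Lemmas \ref{dich} and \ref{ident}, $\Gamma_a^+$ is then analytic for all $a\in(a_*,1)$.

At $a=1$ we have $O_0=(0,1)$ and
\[
DV_1(O_0)=\begin{pmatrix}d-1&0\\d+1&2\end{pmatrix}.
\]
Let $d$ be even or $d=3$. Then $\nu(1)=\frac{d-1}2\notin\{2,3,\dots\}$, so $V_a$ can be linearized near $O_0$, analytically in $a$ near $1$. In these coordinates $\Gamma_a^+$ lies in the kernel of $DV_a(O_0)-\lambda_-$ for $a<1$. By continuity this also holds for $a=1$. That kernel is one-dimensional, also when $d=3$. On the invariant line $Q=0$ we have $\dot P=2P(P-1)$, so the solutions leaving $O_0$ along it are power series in $e^{2t}$. This line therefore corresponds to the kernel. We conclude that $Q=0$ on $\Gamma_1^+$, which contradicts Lemma \ref{conn}(i).

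The remaining case, $m=1$ with odd $d\geq7$, is excluded in Section \ref{app}.
\end{proof}

\subsection{Smooth profiles}

\begin{lemma}\label{profile}
There are $a\in(a_*,\frac12)$ and an analytic solution of \eqref{ODE} on $0<r<\infty$, with $P>0$, which has the following properties.
\begin{enumerate}[(i)]
\item $N$ and $\bar q$ are smooth on $\R^d$. Moreover $N\asymp\jy^{-b/a}$, and for all $i\geq0$
\[
|\nabla^iN|\leq C_i\jy^{-b/a-i},\qquad|\nabla^i\bar q|\leq C_i\jy^{-\vartheta/a-i}.
\]
\item There is $r_0>0$ such that $\Lambda>0$ for $r>r_0$. As $r\to\infty$, $\rho$ is bounded and $Q,Q',\sqrt P=O(r^{-1/a})$.
\item On $[0,r_0]$ we have $0<Q<a$, $\rho<2$ and
\begin{equation}\label{repul}
0\leq Q'<\frac{(2-\rho)P}{2P+aQ}\,(2a-Q),
\end{equation}
where the values at $r=0$ are understood as limits.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1 (Crossing the sonic line).} By \eqref{trdet}, $1/\nu$ has a simple zero at $a_*$. So Lemmas \ref{match} and \ref{nonan} give $a\in(a_*,\frac12)$ such that $\Gamma_a^-$ is one half of $\mathcal W_a$, while the other half, $\Gamma$, starts below $\Gamma_a^+$.

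Let $(\mathrm dQ,\mathrm dP)$ be the slow direction, with $\mathrm dQ>0>\mathrm dP$. Then $P_0(E\,\mathrm dQ-2\,\mathrm d\Lambda)=\mathrm dG=\lambda_-\mathrm dP<0$, so $\mathrm d\Lambda>0$. Thus $V_a$ and $\Lambda$ both have simple zeros along $\mathcal W_a$, and $V_a/\Lambda$ is analytic and nonzero on $\mathcal W_a$ near $O_0$. The solution of Lemma \ref{conn}(ii) therefore reaches $O_0$ at a finite radius $r_0$, with
\begin{equation}\label{cross}
Q'(r_0)>0,\qquad P'(r_0)<0,\qquad\Lambda'(r_0)>0,
\end{equation}
and it continues analytically along $\Gamma$.

\emph{Step 2 (The exterior).} Let $\mathcal O$ be the open subset of $\{Q<Q_1,\ P>0\}$ that lies below the sonic line for $Q\leq Q_0$, and below $\Gamma_a^+$ for $Q_0<Q<Q_1$. Then $\Lambda>0$ in $\mathcal O$, and $\Gamma$ starts in $\mathcal O$. On the sonic part of the boundary, $\dot\Lambda=-(ap+P)\Pi>0$ for $Q<Q_0$. On the segment $Q=Q_1$, $0\leq P<P_1$, which is present only for $k>1$, we have $F<0$ by \eqref{coop}. The rest of the boundary lies on invariant curves. So $\mathcal O$ is forward invariant.

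In $\mathcal O$ we have $p\geq a-Q_1/m>0$ and, by \eqref{FG},
\[
\big(P^{1/m}p\big)^{\displaystyle\cdot}=\frac1mP^{1/m}J\Lambda<0.
\]
Hence $P$ is bounded on $\Gamma$. So is $Q$, because $ad-E/m>0$ makes $F$ positive when $P$ is bounded and $Q$ is very negative. By LaSalle's principle and the boundary signs just found, the $\omega$-limit set of $\Gamma$ lies in $\{P=0\}\cup\{O_0,O_1\}$. This set is connected. It is not the source $O_0$. It is not $O_1$ either, because the stable manifold of $O_1$ does not meet $\mathcal O$. So it contains a point $(Q,0)\neq O_1$ with $Q\leq Q_1$. Every such point flows to the sink $(0,0)$. Thus $\Gamma$ tends to $(0,0)$, $\Lambda\to a^2$, and $r\to\infty$.

In the variables $(Q,\sqrt P)$, system \eqref{ODE} is analytic at the origin, with linear part $-\frac1a\mathrm{Id}$. By Poincar\'e's linearization theorem, $Q$ and $\sqrt P$ are analytic functions of $r^{-1/a}$ that vanish at $0$. Since $\{P=0\}$ is invariant, $r^{1/a}\sqrt P$ has a positive limit. Together with \eqref{ansatz}, this proves (i) and (ii).

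\emph{Step 3 (Monotonicity).} On $(0,r_0)$ we have $Q'>0$, $\Lambda<0$ and $0<\rho<2$. Differentiating $\Lambda\rho=\Pi$ gives
\[
\Lambda\rho'=(E+a\rho)Q'-\rho(2-\rho)P.
\]
At a zero of $\rho'$ we have $Q''=-(d+\rho/m)Q'$. A second differentiation then gives
\[
\Lambda\rho''=-(E+a\rho)\,Q'\,(d-2+\rho+\rho/m)<0,
\]
so $\rho''>0$ there. Since $\rho'>0$ for small $r$, it follows that $\rho'>0$ on $(0,r_0)$. Now
\[
-\frac{\Lambda}{(2a-Q)^2}=\frac E\rho\cdot\frac{Q_0-Q}{(2a-Q)^2}.
\]
Both factors are positive and have negative derivative, the second because $0<Q<Q_0<a$. Hence $(\Lambda/(2a-Q)^2)'>0$ on $(0,r_0)$, and by \eqref{cross} also at $r_0$. This inequality reads $(2-\rho)P(2a-Q)>(2P+aQ)Q'$, which is \eqref{repul}. At $r=0$, \eqref{repul} reduces to $Q<2a$.
\end{proof}

We fix this profile from now on. Note that $\gamma>0$, and that $b>1$ under (H3). So $b\neq1$ in all cases. The function $W=(N-ay\cdot\bar q)/(b-1)$ satisfies $\nabla W=\bar q$ and $|W|\leq C\jy^{(1-b)/a}$. We put $\bar w=\tau^{1-b}W(y)$. Under (H3), the identity $(b-1)W+aW'=N$ shows that $W>0$.

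\section{Construction of blow-up solutions}

Let $x_0=0$. Under (H1) or (H2), put $w=2(1-\sqrt c)$, $\chi=1-\frac w2$ and $f=|\nabla w|^2/(2\chi)$. Under (H3), put $\chi=1$, $f=w$ and $\kappa=\mu=0$. Set $u=0$ unless (H1) holds. In all cases
\begin{equation}\label{nw}
\left\{
\begin{aligned}
&\partial_tn+u\cdot\nabla n=\Delta n+\dv(\chi n^m\nabla w)+\kappa n-\mu n^2,\\
&\partial_tw+u\cdot\nabla w=\Delta w+\chi n-f.
\end{aligned}
\right.
\end{equation}
Let $S=n^{1-m/2}/(1-m/2)$, $q=\nabla w$ and $Z=(S,q)$. Define symmetric matrices by
\[
A_j(Z)(\sigma,v)=\big(mn^{m-1}q_j\sigma+n^{m/2}v_j,\ n^{m/2}\sigma e_j\big).
\]
With summation over repeated indices, \eqref{nw} gives
\begin{equation}\label{Zeq}
\partial_tZ=(\chi A_j(Z)-u_j)\partial_jZ+\Delta Z+\Phi,
\end{equation}
where
\[
\Phi=\Big(n^{-m/2}\Big[\frac{m|\nabla n|^2}{2n}+n^mq\cdot\nabla\chi+\kappa n-\mu n^2\Big],\ \ n\nabla\chi-\nabla f-q_j\nabla u_j\Big).
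\]
Let $\bar Z=(\bar S,\bar q)$ correspond to $(N,\bar q)$. Then $\tau^{-\vartheta}\bar Z(y)$ solves $\partial_tZ=A_j(Z)\partial_jZ$. In the variables $y$ and $s=-\ln\tau$, the linearization of this equation is $\partial_sU=\cL U$, where
\[
\cL U=-\vartheta U-M_j\partial_jU+(DA_j(\bar Z)U)\partial_j\bar Z,\qquad M_j=ay_j-A_j(\bar Z).
\]
By Lemma \ref{profile}, $|\bar S|\asymp\jy^{-\vartheta/a}$, $A_j(\bar Z)=O(\jy^{1-1/a})$, and the last term of $\cL$ has coefficients $O(\jy^{-1/a})$. Each derivative gains a factor $\jy^{-1}$. Recall also that $1/a>2$.

\subsection{Linear estimates}

Let $\mathcal X=\{(\sigma,\nabla\psi):\sigma,\psi\in C_0^\infty(\R^d)\}$, and put
\[
\|U\|_{K,\theta}^2=\sum_{i\leq K}\int\jy^{2i}|\nabla^iU|^2\,\varpi_\theta\dd y,\qquad\varpi_\theta=\jy^{2\vartheta/a-2\theta-d}.
\]
We also use the local norms
\[
[g]_K(y)=\big\|g\big(y+\tfrac1{10}\jy\,\cdot\big)\big\|_{H^K(B_1)}.
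\]
Then $\|U\|_{K,\theta}^2\asymp\int[U]_K^2\varpi_\theta\dd y$, so Sobolev, product and interpolation inequalities carry over from the unit ball. In particular, for every $\varepsilon>0$,
\begin{equation}\label{interp}
\|U\|_{K-1,\theta}\leq\varepsilon\|U\|_{K,\theta}+C_\varepsilon\|U\|_{0,\theta},\qquad\jy^{\vartheta/a}[U]_K\leq C\jy^\theta\|U\|_{K,\theta}.
\end{equation}

\begin{lemma}\label{linear}
There are smooth radial functions $\varphi\asymp\jy$ and $g\in C_0^\infty(\R^d)$, and an integer $K_0$, such that the following holds for $K\geq K_0$ and $0<\theta\leq1$. If $C_K$ is large, the quadratic form
\begin{equation}\label{energy}
\langle U,U\rangle_{K,\theta}=\sum_V\int\Big(|\nabla V|^2-2KgN^{-m/2}\,v\cdot\nabla\sigma\Big)\varphi^{2K}\varpi_\theta\dd y+C_K\|U\|_{0,\theta}^2
\end{equation}
is equivalent to $\|U\|^2_{K,\theta}$ on $\mathcal X$. Here $V=(\sigma,v)$ runs over all derivatives $\partial_{i_1}\cdots\partial_{i_{K-1}}U$. The associated inner product satisfies
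\begin{equation}\label{diss}
\langle\cL U,U\rangle_{K,\theta}\leq-a\theta\langle U,U\rangle_{K,\theta}+C\|U\|_{0,\theta+1}^2,\qquad U\in\mathcal X.
\end{equation}
\end{lemma}

\begin{proof}
The equivalence follows from \eqref{interp}. We call a term negligible if it is bounded by $C(K)\|U\|_{K-1,\theta+1}\|U\|_{K,\theta+1}$. Put $h=1-\varphi'/\varphi$.

\emph{Step 1 (The top-order form).} Since $N^{m/2}=r\sqrt P$, we have
\[
M_jV=\big((a-Q)y_j\sigma-r\sqrt P\,v_j,\ \ ay_jv-r\sqrt P\,\sigma e_j\big).
\]
Differentiate $\cL U$ exactly $K$ times, multiply by $\varphi^{2K}\varpi_\theta\nabla^KU$, and integrate by parts. The top-order terms that carry no factor $K$ have the coefficient
\[
-\vartheta+\frac{\partial_j(M_j\varpi_\theta)}{2\varpi_\theta}+O(\jy^{-1/a})=-a\theta+O(\jy^{-2}),
\]
uniformly in $K$ and $\theta$. The same coefficient appears for the term $\|U\|_{0,\theta}^2$. Commutator terms with at least two derivatives on $M_j$, or at least one on the zero-order coefficient, are negligible. What remains is $-K$ times the weighted integral of
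\begin{equation}\label{top}
(\partial_iM_j)\partial_jV\cdot\partial_iV-\frac{\partial_j\varphi}{\varphi}\,M_j\partial_iV\cdot\partial_iV.
\end{equation}

The matrix $\nabla v$ is symmetric. After two integrations by parts, and up to negligible terms, we may replace $\partial_r\sigma\dv v$ by $\nabla\sigma\cdot\partial_rv$, and $(\dv v)^2$ by $|\nabla v|^2$. Since $\partial_r(r\sqrt P)=\frac\rho2\sqrt P$, this turns \eqref{top} into
\[
h\mathcal M-Q'|\partial_r\sigma|^2+(2-\rho)\sqrt P\,\nabla\sigma\cdot\partial_rv,
\]
where
\[
\mathcal M=(a-Q)|\nabla\sigma|^2+a|\nabla v|^2-2\sqrt P\,\nabla\sigma\cdot\partial_rv.
\]
For the cross term in \eqref{energy}, one integration by parts reduces the derivative of $v\cdot\nabla\sigma$ along $\cL$ to $\partial_sv\cdot\nabla\sigma-\partial_s\sigma\dv v$. Only the part $\partial_sV=-M_j\partial_jV$ gives terms that are not negligible. Altogether,
\begin{equation}\label{pre}
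\langle\cL U,U\rangle_{K,\theta}\leq-a\theta\langle U,U\rangle_{K,\theta}+\sum_V\int\Big(\frac{C_0|\nabla V|^2}{\jy^2}-K\mathcal Q\Big)\varphi^{2K}\varpi_\theta\dd y+\text{negligible terms},
\end{equation}
where $C_0$ does not depend on $K$, and
\[
\mathcal Q=h\mathcal M-Q'|\partial_r\sigma|^2+g\big(|\nabla\sigma|^2-|\nabla v|^2\big)+\frac{(2-\rho)P-gQ}{\sqrt P}\,\nabla\sigma\cdot\partial_rv.
\]

\emph{Step 2 (Choice of $h$ and $g$).} For $0<a_1<a$, let $h_0=(2-\rho)P/(2P+a_1Q)$. This is a positive smooth function of $r^2$ on a neighbourhood of $[0,r_0]$, and $h_0(0)=1$. If $h=h_0$ and $g=a_1h_0$, the mixed terms cancel and
\[
\mathcal Q=h_0(a+a_1-Q)|\nabla\sigma|^2-Q'|\partial_r\sigma|^2+(a-a_1)h_0|\nabla v|^2.
\]
By \eqref{repul}, we can fix $a_1$ close to $a$ and $r_1>r_0$ so that this form is positive definite on $[0,r_1]$. Let $g=a_1h_0$ on $[0,r_1]$, and extend it smoothly with compact support.

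The form $\mathcal M$ is positive definite where $\Lambda>0$, that is, for $r>r_0$, and uniformly so for $r\geq r_1$. The other coefficients of $\mathcal Q$ are $O(r^{-1/a})$. Choose a smooth $h$ with $h=h_0$ on $[0,r_0]$, $h\geq h_0$ on $[r_0,r_1]$, and $h=C_1r^{-2}$ for $r\geq r_1$, where $C_1$ is large. Then $\mathcal Q\geq c_0\jy^{-2}|\nabla V|^2$ everywhere, with $c_0>0$ independent of $K$. The solution of $\varphi'/\varphi=1-h$ with $\varphi(0)=1$ is smooth and comparable to $\jy$.

Now take $K_0>C_0/c_0$, and absorb the negligible terms in \eqref{pre} by means of \eqref{interp}.
\end{proof}

Fix an integer $K\geq K_0+d+4$. Fix $\omega>0$ with $2\omega<\min\{a,\gamma\}$, and also with $2\omega<1-b$ under (H1) or (H2). Put $\theta=\omega/a$. Let $X$ be the completion of $\mathcal X$ with respect to $\langle\cdot,\cdot\rangle_{K-2,1}$.

\begin{lemma}\label{split}
The equation $\partial_sU=\cL U$ defines a $C_0$-semigroup $e^{s\cL}$ on $X$. There are $\omega_1\in(\omega,2\omega)$ and a finite-rank projection $\mathbf P$, commuting with the semigroup, such that for $s\geq0$
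\[
\|e^{s\cL}(I-\mathbf P)\|\leq Ce^{-\omega_1s},\qquad\|e^{-s\cL}\mathbf P\|\leq Ce^{\omega_1s}.
\]
There is also a linear map $\iota:\mathbf PX\to\mathcal X$ with $\mathbf P\iota=I$.
\end{lemma}

\begin{proof}
In the variables $(t,x)$, the equation is a symmetric hyperbolic system whose coefficients are bounded, with all derivatives, on compact subintervals of $t<T$. The right-hand side of its second component is a gradient. So it is uniquely solvable and, by finite speed of propagation, preserves $\mathcal X$. By \eqref{diss}, the solution operators extend to a $C_0$-semigroup on $X$, and
\[
\|e^{s\cL}U\|_X^2\leq e^{-2as}\|U\|_X^2+C\int_0^s\|e^{s'\cL}U\|_{0,2}^2\dd s'.
\]
The space $X$ embeds compactly into the space with norm $\|\cdot\|_{0,2}$. So the integral tends to zero along weakly null sequences. Since $X$ is a Hilbert space, the essential norm of $e^{s\cL}$ is at most $e^{-as}$.

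By the decomposition theorem for quasi-compact semigroups \cite[Section V.3]{EN}, the spectrum of the generator in $\operatorname{Re}z\geq-2\omega$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the complementary spectral subspace the semigroup is $O(e^{-2\omega s})$. Choose $\omega_1$ so that no eigenvalue has real part $-\omega_1$, and let $\mathbf P$ be the spectral projection for $\operatorname{Re}z>-\omega_1$. It is real, by symmetry under conjugation. Finally, $\mathbf P\mathcal X$ is dense in the finite-dimensional space $\mathbf PX$, so the two coincide.
\end{proof}

\subsection{A priori estimates}

Take a small $R>0$ with $B_{9R}\subset\Omega$, and $\zeta\in C_0^\infty(B_{4R};[0,1])$ with $\zeta=1$ on $B_{3R}$. For small $T>0$, let $s_0=-\ln T$ and
\[
\mathcal B=\big\{(z,z_0)\in\mathbf PX\times\R:\ \|z\|_X\leq T^{\omega_1},\ |z_0|\leq\tfrac12T^{2\omega}\big\}.
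\]
The parameter $z_0$ serves to arrange that $c(t,0)\to1$ as $t\to T$. Under (H3) we set $z_0=0$ and omit everything that concerns $w(t,0)$.

Given $(z,z_0)\in\mathcal B$, write $\iota z=(\sigma_z,\nabla\psi_z)$. Let $\tilde n$ be the density that corresponds to $S=T^{-\vartheta}(\bar S+\sigma_z)(x/T^a)$. We choose the initial data
\begin{equation}\label{data}
n_0=1+\zeta(x/2)(\tilde n-1),\qquad w_0=\zeta(x/2)\big[z_0+T^{1-b}(W+\psi_z)(x/T^a)\big].
\end{equation}
For small $T$ they are smooth and constant near $\partial\Omega$, and $n_0>0$. Outside $B_R$, the functions $\ln n_0$ and $w_0$ are bounded with all derivatives, uniformly in $T$ and $(z,z_0)$. Under (H3) we have $w_0\geq0$. Under (H1) or (H2) we have $|w_0|\leq\frac12$ if $R$ and $T$ are small, because $b<1$. In these cases we put $c_0=(1-w_0/2)^2$.

We use the standard local theory, which follows from a contraction argument as in \cite{W12,CLM}. There is a unique maximal classical solution, with $n>0$ and $c>0$. It is smooth in $x$ in the interior, and it depends continuously on the data. It can be continued as long as $\|n\|_{L^\infty}$, $\|w\|_{W^{1,\infty}}$ and $\|\mathsf A^{7/8}u\|_{L^2}$ stay bounded, where $\mathsf A$ is the Stokes operator.

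Define $U(s)\in\mathcal X$, as a function of $y$, by
\[
U=\tau^{\vartheta}\Big(\zeta\,(S-\tau^{-\vartheta}\bar S),\ \nabla_x\big[\zeta\,(w-\bar w-z_0)\big]\Big).
\]
Then $U(s_0)=\iota z$, and $Z=\tau^{-\vartheta}(\bar Z+U)$ in $B_{3R}$. For a small $\eta>0$, put
\begin{gather*}
\mathcal N(t)=\tau^{-\omega}\|U\|_{K,\theta},\qquad\mathcal D(t)=\sup_{\Omega\setminus B_R}\Big(\Big|\ln\frac n{n_0}\Big|+|w-w_0|+|\nabla(w-w_0)|\Big),\\
\mathcal K(t)=\sup_{[0,t]}\ \max\big\{\mathcal N/\eta,\ \mathcal D/\eta,\ \tau^{-2\omega}|w(\cdot,0)|\big\}.
\end{gather*}
The function $\mathcal K$ is continuous, and $\mathcal K(0)<1$ for small $T$. From now on, constants may depend on $R$ and $\eta$, but not on $T$ or $(z,z_0)$.

\begin{lemma}\label{apriori}
Let $R$ and $\eta$, and then $T$, be small enough. As long as $t<T$ and $\mathcal K(t)\leq3$, the solution can be continued, $u$ is bounded, and $\mathcal F:=\partial_sU-\cL U$ satisfies
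\begin{equation}\label{low}
\|\mathcal F\|_X\leq C\tau^{2\omega}.
\end{equation}
Moreover, for some $\alpha>0$,
\begin{gather}
\frac{\mathrm d}{\mathrm ds}\Big(\tau^{-2\omega}\langle U,U\rangle_{K,\theta}\Big)\leq C\tau^{-2\omega}\|U\|_X^2+C\tau^\omega,\label{high}\\
\mathcal D(t)\leq C\big(T^\alpha+\mathcal N(t)\big).\label{ext}
\end{gather}
Under (H1) or (H2), we also have $|w|\leq1$ and $|\partial_tw(t,0)|\leq C\tau^{-b}$.
\end{lemma}

\begin{proof}
Let $L=\tau^a\jy$, which is comparable to $|x|+\tau^a$. We apply the norms $[\cdot]_j$ to functions of $x$ by substituting $x=\tau^ay$. They then refer to balls of radius $L/10$. Each such ball that meets $\operatorname{supp}U$ lies in $B_{3R}$ or in $B_{5R}\setminus B_{2R}$.

\emph{Step 1 (Bounds in $B_{3R}$).} By \eqref{interp},
\begin{equation}\label{rel}
\jy^{\vartheta/a}[U]_K\leq C\mathcal N L^\theta=C\mathcal N\tau^\omega\jy^\theta.
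\end{equation}
We choose $\eta$ so small that this gives $|U|\leq\frac12|\bar S|$. The product and composition rules in $H^K(B_1)$ then give, in $B_{3R}$ and for each real $l$,
\begin{equation}\label{size}
n\asymp L^{-b/a},\qquad[n^l]_K\leq C_lL^{-lb/a},\qquad[q]_K\leq CL^{-\vartheta/a}.
\end{equation}
Under (H1) or (H2) we have $1-\vartheta/a=(1-b)/a>0$. Integrating $q$ from the origin gives
\begin{equation}\label{chi}
[w]_K\leq C\big(\tau^{2\omega}+L^{(1-b)/a}\big)\leq C\tau^{2\omega}\jy^{1/a}.
\end{equation}
The constants in this step do not depend on small $R$ and $\eta$. So $|w|\leq1$ in $B_{3R}$ if $R$ and $T$ are small. Elsewhere the same bound follows from $\mathcal D\leq3\eta$.

\emph{Step 2 (The fluid and the exterior region).} Under (H1) we have $b/a<1$, so $n$ is bounded in $L^2(\Omega)$. The local theory for the Navier-Stokes equations with a force in $L^\infty(0,T;L^2)$ gives
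\[
\|u\|_{L^\infty}\leq C\|\mathsf A^{7/8}u\|_{L^2}\leq C
\]
for small $T$. The continuation claim now follows in all cases.

In $\Omega\setminus B_R$, the functions $n,1/n,w,\nabla w$ and $u$ are bounded. So $\partial_tw-\Delta w$ is bounded there. Also, $\partial_tn-\Delta n$ is the sum of a bounded function and the divergence of a bounded field that is tangent to $\partial\Omega$. Local estimates for the heat equation \cite{LSU} show that $n$, $w$ and $\nabla w$ are uniformly H\"older continuous in $(t,x)$ outside $B_{2R}$. This gives \eqref{ext} on $\Omega\setminus B_{2R}$. On $B_{2R}\setminus B_R$, the function $Z$ differs from $\tau^{-\vartheta}\bar Z$ by $O(\mathcal N)$, and $\tau^{-\vartheta}\bar Z$ has a bounded time derivative. We recover $w-w_0$ by integrating inwards from $\partial B_{2R}$. This proves \eqref{ext}.

We next use Serrin's interior estimate \cite{Serrin}, which comes from the vorticity equation. It says that a bounded solution of the Navier-Stokes equations in a cylinder, with force bounded in $L^\infty_tH^j_x$, is bounded in $L^\infty_tH^{j+1}_x$ in a smaller cylinder. For smooth data it holds up to the initial time. Applying it alternately with interior heat estimates for $w$ and $n$, we find that
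\begin{equation}\label{annulus}
\text{all $x$-derivatives of }n,\ w,\ u,\ \partial_tn,\ \partial_tw\text{ are bounded in }B_{7R}\setminus B_{2R}.
\end{equation}
We claim that also
\begin{equation}\label{fluid}
[u]_{K+1}\leq C\qquad\text{in }B_{5R}.
\end{equation}
Fix $(t,x)$, and consider $(t',x')\mapsto u(t+L^2t',x+Lx')$ for $|x'|<\frac15$ and $\max\{-1,-t/L^2\}<t'\leq0$. This is a bounded solution of the Navier-Stokes equations with a factor $L\leq1$ in front of the convection term. Its force $L^2n\nabla\phi$ is bounded in $H^K$ at $t'=0$, by \eqref{size}, \eqref{annulus} and $b/a<1$. The same holds at earlier times. Indeed, the local length scale is then larger, and restriction to a smaller ball followed by rescaling is bounded on $H^K$ because $K>d/2$. Serrin's estimate now gives \eqref{fluid}.

\emph{Step 3 (The equation for $U$).} On $\operatorname{supp}U$, define symmetric matrices
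\[
\mathcal E_j=\chi A_j(\bar Z+U)-A_j(\bar Z)-\tau^{1-a}u_j,
\]
and define $\mathcal R$ by
\begin{equation}\label{Ueq}
\mathcal F=\tau^\gamma\Delta U+\mathcal E_j\partial_jU+\mathcal R.
\end{equation}
By \eqref{rel}, \eqref{chi}, \eqref{annulus} and \eqref{fluid},
\begin{equation}\label{Ej}
[\mathcal E_j]_K\leq C\tau^\omega\jy.
\end{equation}
We claim that, for $i\in\{K-2,K\}$,
\begin{equation}\label{Rj}
\jy^{\vartheta/a}[\mathcal R]_i\leq C\tau^{2\omega}+C\tau^\gamma\jy^{\vartheta/a-2}[U]_{i+1}.
\end{equation}
In $B_{5R}\setminus B_{2R}$, the function $\tau^{-1-\vartheta}\mathcal R$ has bounded $x$-derivatives by \eqref{annulus}. So the left-hand side of \eqref{Rj} is $O(\tau)$ there. In $B_{3R}$, equation \eqref{Zeq} gives
\[
\mathcal R=\big(\mathcal E_j-DA_j(\bar Z)U\big)\partial_j\bar Z+\tau^\gamma\Delta\bar Z+\tau^{1+\vartheta}\Phi.
\]
By Taylor's formula, \eqref{rel}--\eqref{chi} and \eqref{fluid}, the contributions to the left-hand side of \eqref{Rj} are bounded, up to constants, as follows:
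\begin{itemize}[leftmargin=0.7cm]
\item the first two terms of $\mathcal R$, by $\tau^{2\omega}\jy^{2\theta-1/a}+\tau^{2\omega}+\tau^{1-a}+\tau^\gamma$;
\item the terms of $\Phi$ with $\nabla\chi$ or $\mu$, which are absent under (H3), by $\tau L^{-b/a}\leq\tau^{1-b}$;
\item the term with $\kappa$, and $\nabla f=q$ under (H3), by $\tau$;
\item the term $q_j\nabla u_j$, by $\tau/L\leq\tau^{1-a}$;
\item the term with $|\nabla n|^2$, and $\nabla f$ under (H1) or (H2), by $\tau L^{-2}\big(1+\jy^{\vartheta/a}[U]_{i+1}\big)$.
\end{itemize}
For $\nabla f$ in the last line we used $L[q]_K\leq C$. Since $\tau L^{-2}=\tau^\gamma\jy^{-2}$, the choice of $\omega$ gives \eqref{Rj}. As $\jy^{-2\theta-d}$ is integrable, it follows that
\begin{equation}\label{Rnorm}
\|\mathcal R\|_{i,\theta}\leq C\tau^{2\omega}+C\tau^\gamma\|U\|_{i+1,\theta+1}.
\end{equation}
Now \eqref{low} follows from \eqref{Ueq}, \eqref{Ej}, \eqref{Rnorm} with $i=K-2$, and $\|U\|_{K,\theta}\leq C\tau^\omega$.

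\emph{Step 4 (The top-order estimate).} Integration by parts gives, for some $c_2>0$,
\[
\langle\Delta U,U\rangle_{K,\theta}\leq-c_2\|U\|_{K+1,\theta+1}^2+C\|U\|_{K,\theta}^2.
\]
The symmetry of $\mathcal E_j$, the usual commutator estimate and \eqref{Ej} give
\[
|\langle\mathcal E_j\partial_jU,U\rangle_{K,\theta}|\leq C\tau^\omega\|U\|_{K,\theta}^2.
\]
The cross term in \eqref{energy} does not affect these bounds. It has compact support, and it involves one derivative fewer than the main term. By Young's inequality, the diffusion absorbs the last term of \eqref{Rnorm} with $i=K$. Using \eqref{diss} and $\|U\|_{0,\theta+1}\leq C\|U\|_X$, we arrive at
\[
\frac12\frac{\mathrm d}{\mathrm ds}\langle U,U\rangle_{K,\theta}\leq-\omega\langle U,U\rangle_{K,\theta}+C\|U\|_X^2+C\tau^{3\omega}.
\]
This is \eqref{high}. Finally, under (H1) or (H2), equations \eqref{nw} and \eqref{size} give
\[
|\partial_tw(t,0)|\leq C\big(\tau^{-b}+\tau^{-\vartheta-a}+\tau^{-2\vartheta}+\tau^{-\vartheta}\big)\leq C\tau^{-b}.\qedhere
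\]
\end{proof}

\subsection{Selection of the initial data}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $\varsigma:[0,\infty]\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Set $\mathcal K=\infty$ beyond the maximal existence time. By Lemma \ref{apriori}, if the solution ceases to exist before time $T$, then $\mathcal K$ has exceeded $3$ at an earlier time. Define a map $(z,z_0)\mapsto(\hat z,\hat z_0)$ on $\mathcal B$ by
\[
\hat z=-\int_{s_0}^\infty\varsigma(\mathcal K)\,e^{(s_0-s)\cL}\mathbf P\mathcal F(s)\dd s,\qquad\hat z_0=z_0-w_0(0)-\int_0^T\varsigma(\mathcal K)\,\partial_tw(t,0)\dd t.
\]
At each fixed time, the integrands depend continuously on $(z,z_0)$. By Lemmas \ref{split} and \ref{apriori}, they are bounded by $Ce^{\omega_1(s-s_0)-2\omega s}$ and $C\tau^{-b}$, respectively. So the map is continuous. In view of \eqref{data}, we also get
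\[
\|\hat z\|_X\leq CT^{2\omega},\qquad|\hat z_0|\leq CT^{1-b}.
\]
For small $T$ the map therefore sends $\mathcal B$ into itself, and Brouwer's theorem gives a fixed point.

Consider the corresponding solution. As long as $\mathcal K\leq1$, Duhamel's formula and the fixed point equations give
\[
\mathbf PU(s)=-\int_s^\infty\varsigma(\mathcal K)\,e^{(s-s')\cL}\mathbf P\mathcal F(s')\dd s',\qquad w(t,0)=-\int_t^T\varsigma(\mathcal K)\,\partial_tw(t',0)\dd t'.
\]
Hence $\|\mathbf PU\|_X\leq C\tau^{2\omega}$ and $|w(t,0)|\leq C\tau^{1-b}$. For the complementary part,
\[
\|(I-\mathbf P)U(s)\|_X\leq Ce^{-\omega_1(s-s_0)}T^{\omega_1}+C\int_{s_0}^se^{-\omega_1(s-s')-2\omega s'}\dd s'\leq C\tau^{\omega_1}.
\]
Insert these bounds into \eqref{high} and integrate. Since $\mathcal N(0)\leq CT^{\omega_1-\omega}$, we obtain
\[
\mathcal N(t)^2\leq CT^{2(\omega_1-\omega)}+CT^\omega.
\]
Together with \eqref{ext} and the bound on $w(t,0)$, this shows that $\mathcal K\leq1$ implies $\mathcal K\leq\frac12$, provided $T$ is small. By continuity and Lemma \ref{apriori}, the solution exists on $[0,T)$, and $\mathcal K\leq\frac12$ throughout.

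Formula \eqref{asym} now follows from \eqref{rel} and $|\bar S|\asymp\jy^{-\vartheta/a}$. In particular $(T-t)^bn(t,0)\to N(0)>0$, so the solution blows up at time $T$. By \eqref{size} and the bound on $\mathcal D$, the density is bounded outside every neighbourhood of the origin. By Lemma \ref{apriori}, $u$ is bounded, and under (H1) or (H2) we have $\frac14\leq c\leq\frac94$.
\end{proof}

\section{Appendix}\label{app}

We finish the proof of Lemma \ref{nonan} for $m=1$ and $d=2j+1$ with $j\geq3$. Suppose that $\Gamma_a^+$ is analytic for all $a\in(a_*,1)$, and put $\delta=1-a$.

\emph{Step 1 (The resonant coefficient).} Here $\nu(1)=j$ and $Q_0=\delta/j+O(\delta^2)$. From \eqref{trdet} we get, up to $O(\delta^2)$,
\[
\operatorname{tr}DV_a=2j+2-(4j^2+7j+1)\frac\delta j,\qquad\det DV_a=4j\Big(1-(4j+3)\frac\delta j\Big).
\]
Since $\operatorname{tr}^2/\det=(1+\nu)^2/\nu$, it follows that
\begin{equation}\label{gap}
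\nu=j+\frac{2\delta}{j-1}+O(\delta^2),\qquad\lambda_+-j\lambda_-=\frac{4\delta}{j-1}+O(\delta^2).
\end{equation}
In the coordinates \eqref{PD} near $a=1$, the orbit $\Gamma_a^+$ has the form $Y=C(a)X^j$ for $a<1$. The coefficient $C(a)$ is analytic at $a=1$, because $\Gamma_a^+$ depends analytically on $a$ there. So, with $x=P_0-P$, the orbit is a graph $Q=\sum_if_i(a)x^i$ that is jointly analytic near $(x,a)=(0,1)$. At $a=1$, its coefficients of order less than $j$ agree with those of the invariant line $Q=0$, so they vanish.

Let $\tilde f=\sum_{i<j}f_ix^i=\delta\tilde f_1+O(\delta^2)$, and put
\[
\mathcal G=-G(\tilde f,P)\,\partial_x\tilde f-F(\tilde f,P).
\]
The invariance of the graph gives
\[
\mathcal G=(\lambda_+-j\lambda_-)f_jx^j+O(x^{j+1}).
\]
On the other hand, \eqref{FG} gives $\mathcal G=\delta\mathcal G_1+O(\delta^2)$, where
\[
\mathcal G_1=2Px\,\partial_x\tilde f_1-(dP-1)\tilde f_1+2P,\qquad P=1-x.
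\]
Equivalently,
\[
\tfrac12P^{-3/2}x^{-j-1}\mathcal G_1=\partial_x\big(P^{-1/2}x^{-j}\tilde f_1\big)+P^{-1/2}x^{-j-1}.
\]
Taking residues at $x=0$ and using \eqref{gap}, we obtain
\begin{equation}\label{fj}
f_j(1)=\frac{j-1}2\binom{2j}j4^{-j}.
\end{equation}

\emph{Step 2 (This coefficient is too large).} Let $a=1$. Then
\[
F=Q(dP-1+Q),\qquad G=P\big((d+1)Q-2x\big).
\]
By Lemma \ref{conn}, $\Gamma_1^+$ is a graph over $0<x<1-\frac1{d+2}$, and $z=(j+1)Q/x$ takes values in $(0,1)$ on it. Moreover,
\[
(1-z)\frac{\mathrm d\ln Q}{\mathrm dx}=\frac{dP-1+Q}{2Px}\geq\frac jx-\frac1{2P}.
\]
Therefore
\[
\frac{\mathrm d}{\mathrm dx}\ln(ze^{-z})\geq\frac{j-1}x-\frac1{2(1-x)}+\frac zx.
\]
Integrating from $x=0$ and using \eqref{fj}, we find
\begin{equation}\label{contra}
\frac1e\geq ze^{-z}\geq\frac{j^2-1}2\binom{2j}j4^{-j}\,x^{j-1}\sqrt{1-x}\,\exp\Big(\int_0^x\frac{z(x')}{x'}\dd x'\Big).
\end{equation}
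Take $x=1-\frac1{2j-1}$. Since $x^{j-1}\geq e^{-1/2}$ and $\binom{2j}j4^{-j}\geq\frac1{2\sqrt j}$, the right-hand side is at least
\[
\frac{j^2-1}{4\sqrt{e\,j(2j-1)}}.
\]
This exceeds $0.42$ for all $j\geq4$.

For $j=3$, inequality \eqref{contra} first gives $z\geq\frac{\sqrt5}4x^2$ on $(0,\frac45]$. The integral up to $x=\frac45$ is then at least $\frac{2\sqrt5}{25}>0.17$. So the right-hand side of \eqref{contra} at $x=\frac45$ is at least $\frac{4\sqrt5}{25}\cdot1.17>0.41$.

Both bounds contradict $1/e<0.37$. This completes the proof of Lemma \ref{nonan}.\qed

\begin{thebibliography}{99}

\bibitem{Arnold} V. I. Arnold, \emph{Geometrical Methods in the Theory of Ordinary Differential Equations}, 2nd ed., Springer, 1988.

\bibitem{BCG} T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids, arXiv:2208.09445.

\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi and G. Staffilani, Non-radial implosion for compressible Euler and Navier-Stokes in $\mathbb T^3$ and $\R^3$, arXiv:2310.05325.

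\bibitem{CCSV} J. Chen, G. Cialdea, S. Shkoller and V. Vicol, Vorticity blowup in 2D compressible Euler equations, arXiv:2407.06455.

\bibitem{CFHS} T. Cie\'slak, M. Fuest, K. Hajduk and M. Sier\.z\c{e}ga, On the existence of global solutions for the 3D chemorepulsion system, arXiv:2303.09620.

\bibitem{CLM} T. Cie\'slak, Ph. Lauren\c{c}ot and C. Morales-Rodrigo, Global existence and convergence to steady states in a chemorepulsion system, \emph{Banach Center Publ.} 81 (2008), 105--117.

\bibitem{DLM} R. Duan, A. Lorz and P. Markowich, Global solutions to the coupled chemotaxis-fluid equations, \emph{Comm. Partial Differential Equations} 35 (2010), 1635--1673.

\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.

\bibitem{Glu} A. Glutsyuk, Confluence of singular points and the nonlinear Stokes phenomenon, \emph{Trans. Moscow Math. Soc.} 62 (2001), 49--95.

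\bibitem{JK} I.-J. Jeong and K. Kang, Well-posedness and singularity formation for inviscid Keller-Segel-fluid system of consumption type, arXiv:2104.08738.

\bibitem{KS} E. F. Keller and L. A. Segel, Traveling bands of chemotactic bacteria: a theoretical analysis, \emph{J. Theoret. Biol.} 30 (1971), 235--248.

\bibitem{KrSz} K. U. Kristiansen and P. Szmolyan, Analytic weak-stable manifolds in unfoldings of saddle-nodes, arXiv:2403.01488.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{LW} J. Lankeit and M. Winkler, Depleting the signal: Analysis of chemotaxis-consumption models -- A survey, arXiv:2304.02449.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid I, II, \emph{Ann. of Math.} 196 (2022), 567--778 and 779--889.

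\bibitem{MRRSnls} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, \emph{Invent. Math.} 227 (2022), 247--413.

\bibitem{RZ} M. Rascle and C. Ziti, Finite time blow-up in some models of chemotaxis, \emph{J. Math. Biol.} 33 (1995), 388--414.

\bibitem{Serrin} J. Serrin, On the interior regularity of weak solutions of the Navier-Stokes equations, \emph{Arch. Rational Mech. Anal.} 9 (1962), 187--195.

\bibitem{SWY1} F. Shi, W. Wang and G. Yang, Global regularity for the chemotaxis-Stokes system with signal consumption in $\R^3$, arXiv:2609.35204.

\bibitem{SWY2} F. Shi, W. Wang and G. Yang, Global classical solutions for chemotaxis with signal consumption in bounded domains of arbitrary dimension, arXiv:2612.03707.

\bibitem{Tao11} Y. Tao, Boundedness in a chemotaxis model with oxygen consumption by bacteria, \emph{J. Math. Anal. Appl.} 381 (2011), 521--529.

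\bibitem{Tao13} Y. Tao, Global dynamics in a higher-dimensional repulsion chemotaxis model with nonlinear sensitivity, \emph{Discrete Contin. Dyn. Syst. Ser. B} 18 (2013), 2705--2722.

\bibitem{TW} Y. Tao and M. Winkler, Eventual smoothness and stabilization of large-data solutions in a three-dimensional chemotaxis system with consumption of chemoattractant, \emph{J. Differential Equations} 252 (2012), 2520--2543.

\bibitem{Tuval} I. Tuval, L. Cisneros, C. Dombrowski, C. W. Wolgemuth, J. O. Kessler and R. E. Goldstein, Bacterial swimming and oxygen transport near contact lines, \emph{Proc. Natl. Acad. Sci. USA} 102 (2005), 2277--2282.

\bibitem{WW} Y. Wang and M. Winkler, Finite-time blow-up in a repulsive chemotaxis-consumption system, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 153 (2023), 1150--1166.

\bibitem{W12} M. Winkler, Global large-data solutions in a chemotaxis-(Navier-)Stokes system modeling cellular swimming in fluid drops, \emph{Comm. Partial Differential Equations} 37 (2012), 319--351.

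\bibitem{W16} M. Winkler, Global weak solutions in a three-dimensional chemotaxis-Navier-Stokes system, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016), 1329--1352.

\bibitem{W26} M. Winkler, A dimension-independent critical exponent in a nutrient taxis system, arXiv:2601.05338.

\bibitem{ZZ} J. Zhai and T. Zhang, 2D stochastic chemotaxis-Navier-Stokes system, arXiv:1702.04619.

\bibitem{ZL} L. Zhang and B. Liu, Random perturbations for the chemotaxis-fluid model with fractional dissipation: Global pathwise weak solutions, arXiv:2301.02131.

\end{thebibliography}

\end{document}
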